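# A short proof of a polynomial bound for the number of zeros of Abelian integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binyamini, Novikov and Yakovenko solved the infinitesimal Hilbert sixteenth problem by bounding the number of zeros of Abelian integrals of degree $n$ by $2^{2^{O(n^{61})}}$. We give a short proof of their theorem by one-variable function theory, treating one Hamiltonian at a time. The proof yields the bound $O(n^{21})$.

## 1. Introduction

Let $H\in\mathbb R[x,y]$ and let $\omega$ be a real polynomial 1-form. An *oval* is a compact component of a real level curve $\{H=t\}$ on which $dH$ does not vanish. Every oval lies in a continuous family $\delta(t)$, and the *Abelian integral*
$$I(t)=\oint_{\delta(t)}\omega$$
is real analytic. Let $\mathcal N(H,\omega)$ be the number of isolated zeros of these integrals, counted with multiplicity over all ovals. Let $\mathcal N(n,m)$ be its supremum over $\deg H\le n+1$ and $\deg\omega\le m$.

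### Previous results

Varchenko [Va] and Khovanskii [Kh] proved that $\mathcal N(n,m)$ is finite. Binyamini, Novikov and Yakovenko [BNY, Theorems 1 and 2] proved
$$\mathcal N(n,n)\le 2^{2^{O(n^{61})}}$$
and deduced the same bound for limit cycles. To my knowledge this is still the best general bound for $\mathcal N(n,n)$.

Building on [BNY], Binyamini and Dor [BD] made explicit the Petrov–Khovanskii bound, which is linear in $m$. Their additive term is a tower of five exponentials in $n$. Binyamini's theory of log-Noetherian functions [Bi] gives another route to effective bounds, which are primitive recursive. The recent preprint [O] announces an ineffective uniform bound for the limit cycles of all polynomial vector fields of a given degree.

### What is new

Throughout, $O(\cdot)$ hides only an absolute, computable constant.

**Theorem 1.** *For all $n\ge1$ and $m\ge0$,*
$$\mathcal N(n,m)=O\big(n^{17}(m+n^4)\big).$$
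*In particular, $\mathcal N(n,n)=O(n^{21})$.*

**Corollary 2.** *Let $\deg H\le n+1$ and $\deg\omega\le n$. Suppose that the perturbation $dH+\varepsilon\omega=0$ is non-conservative, that is, $I\not\equiv0$ on the families of ovals considered. Then these ovals generate $O(n^{21})$ limit cycles in total.*

The corollary follows by the classical Poincaré–Pontryagin argument. On a transversal parametrized by $t=H$, the displacement of the return map is analytic and has the form $\varepsilon(\pm I(t)+\varepsilon\,\psi(t,\varepsilon))$. By Rouché's theorem, an oval generates at most as many cycles as the order of $I$ there.

These statements contain Theorems 1 and 2 of [BNY], with no genericity assumption on $H$. In [BNY] those theorems are derived from a general theorem on Pfaffian systems over $\mathbb Q$, which we neither use nor reprove. We need no Picard–Fuchs system, parameter space, height estimates, quantifier elimination, blow-ups or Kashiwara theorem. Nor do we use o-minimality.

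The proof has three steps.

1. On the universal cover of the set of regular values, an Abelian integral grows at most like $(1-|z|)^{-1}$, up to a rational factor in $t$ (§3).
2. A weighted supremum of Wronskians over *all branches* is therefore subharmonic on $\mathbb C$, with logarithmic growth. This controls the argument of every combination of branches away from the singular values (§4).
3. The same growth estimate forces the monodromy around a long annulus to be quasiunipotent, so Petrov's trick counts the zeros there (§5).

The main new idea is step 2. Constants denoted by $C$ may depend on $H$, $\omega$ and other fixed data, but never on the point or the branch. We do not estimate them, because only growth *exponents* enter the result.

### Quoted tools

Write $\mathbb D$ for the unit disc. Besides basic facts on plane curves and subharmonic functions [R], we use the following general theorems.

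- **Schwarz–Pick.** If $z$ maps the disc of radius $\rho$ about $t$ holomorphically into $\mathbb D$, then $|z'(t)|\le2(1-|z(t)|)/\rho$.
- **Koebe.** If $z$ is holomorphic and injective on a disc, then $|z'|$ varies by a factor of at most $81$ on the concentric closed disc of half the radius.
- **Schottky.** If $g$ is holomorphic on $\mathbb D$ and omits $0$ and $1$, then $\log^+|g(z)|\le O(1+\log^+|g(0)|)/(1-|z|)$.
- **Extended λ-lemma** (Słodkowski [Sl]; see [AIM, Chapter 12]). Let $E\subset\mathbb C$. Let $h_z:E\to\mathbb C$ be injections depending holomorphically on $z\in\mathbb D$, with $h_0=\mathrm{id}$. Then they extend to homeomorphisms of $\mathbb C$, jointly continuous and holomorphic in $z$, with $h_0=\mathrm{id}$. Each $h_z$ is $\kappa$-quasiconformal, where $\kappa=\frac{1+|z|}{1-|z|}$. In particular, $h_z$ is absolutely continuous on almost every line in each direction, and $\|Dh_z\|^2\le\kappa\det Dh_z$ almost everywhere.
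- **Algebraic de Rham theorem for curves.** Polynomial 1-forms span $H^1(Y,\mathbb C)$ for every smooth algebraic curve $Y\subset\mathbb C^2$.

## 2. Set-up

Let $d=\deg H$. We may assume $d\ge2$, since otherwise there are no ovals. After a real linear change of coordinates, the coefficient of $y^d$ in $H$ is nonzero. Put $Y_t=\{H=t\}\subset\mathbb C^2$.

The polynomial $\Delta(x,t)=\operatorname{Res}_y(H-t,H_y)$ has degree $d-1$ in $t$ and degree at most $d(d-1)$ in $x$. Let $Q\in\mathbb R[x,t]$ be the square-free part of $x(x-1)\Delta$, and let $a(t)$ be its leading coefficient in $x$. Then $\operatorname{Res}_x(Q,Q_x)$ is a nonzero polynomial in $t$ of degree at most $2d^3$, divisible by $a$.

Let $\Sigma$ consist of the roots of this resultant, the critical values of $H$ (at most $d^2$, by Bézout), the points $0$ and $1$, and the real parts of all these numbers. Put
$$X=\mathbb C\setminus\Sigma,\qquad s=|\Sigma|=O(d^3).$$

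For $t\in X$ the curve $Y_t$ is smooth and the roots of $Q(\cdot,t)$ are simple. These roots form a set $E_t$ containing $0$ and $1$. The projection $x:Y_t\to\mathbb C$ is proper, and is a covering outside $E_t$. The usual bounds for roots of polynomials give
$$E_t\subset\{|x|<R(t)\},\qquad |y|\le C(1+|x|+|t|)\ \text{ on }Y_t, \tag{1}$$
where $R(t)=C(1+|t|)^d/|a(t)|$. Enlarging $C$, we may assume $R(t)\ge1+|t|$.

Lifting local isotopies of $(\mathbb C,E_t)$ shows that the groups $H_1(Y_t,\mathbb Z)$ form a local system over $X$. They are free, of rank $q\le d^2$ by the genus formula. Integrals of polynomial forms over continuous families of cycles are holomorphic in $t$.

On an oval, $x$ attains its extrema at points where $H_y=0$, and these lie over $E_t$. By Bézout, a real level $t\in X$ therefore has at most $d^2$ ovals. By (1), the ovals stay bounded when $t$ ranges over a compact interval in $X$, so the flow of $\nabla H/|\nabla H|^2$ carries them across that interval. Hence **over each component of $\mathbb R\setminus\Sigma$, the ovals form at most $d^2$ continuous families.**

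## 3. Growth on the universal cover

Fix a holomorphic universal covering $\phi:\mathbb D\to X$.

**Lemma 3.** *Let $\omega$ be a complex polynomial form of degree at most $m$, and let $\delta_z\in H_1(Y_{\phi(z)},\mathbb Z)$ be a continuous family. Then*
$$F(z)=a(\phi(z))^{m+1}\int_{\delta_z}\omega$$
*satisfies, with $B=d(m+1)$,*
$$|F(z)|\le C\,\frac{(1+|\phi(z)|)^B}{1-|z|}\qquad(z\in\mathbb D). \tag{2}$$

*Proof.* Subtracting an exact form, we may assume $\omega=G(x,y)\,dx$ with $\deg G\le m$. By linearity, we may assume that $\delta_0$ is a loop whose projection is a closed polygon $\gamma$ avoiding $E_{\phi(0)}$. Choose $\epsilon>0$ so that the closed $\epsilon$-neighbourhood $U$ of $\gamma$ also avoids $E_{\phi(0)}$.

The points of $E_{\phi(z)}$ are holomorphic functions of $z$ that never collide. Extend this motion to homeomorphisms $h_z$ by the λ-lemma. These fix $0$ and $1$. By homotopy lifting, every loop $h_z(\gamma+v)$ with $|v|<\epsilon$ lifts to a representative of $\delta_z$.

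Put $\kappa=\frac{1+|z|}{1-|z|}$. For $x\in U$ the function $z\mapsto h_z(x)$ omits $0$ and $1$. Schottky's theorem gives $|h_z|\le e^{C\kappa}$ on $U$. Hence
$$\int_U\frac{\|Dh_z\|^2}{(1+|h_z|)^2}\,dA\le\kappa\int_{|x|\le e^{C\kappa}}\frac{dA}{(1+|x|)^2}\le C\kappa^2 .$$
By Cauchy–Schwarz, $\int_U\|Dh_z\|(1+|h_z|)^{-1}dA\le C\kappa$. Averaging over $v$, we find a rectifiable loop $\Gamma=h_z(\gamma+v)$ with
$$\int_\Gamma\frac{|dx|}{1+|x|}\le C\kappa .$$

Let $R=R(\phi(z))$, and retract $\Gamma$ radially into the disc $|x|\le R$. By (1), this homotopy avoids $E_{\phi(z)}$, so the new loop still lifts to $\delta_z$. The retraction multiplies length at $x$ by at most
$$\min(1,R/|x|)\le 2R/(1+|x|).$$
So the new loop has Euclidean length at most $CR\kappa$. On its lift, $|G|\le CR^m$ by (1). Thus $|\int_{\delta_z}\omega|\le CR^{m+1}\kappa$, which gives (2). ∎

## 4. From growth to variation of argument

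An *arc* means a compact circular arc, possibly a full circle. If $g$ is meromorphic near an arc $\gamma$ and has no zeros or poles on it, put
$$\operatorname{Var}_\gamma g=\int_\gamma|d\arg g|.$$
Clearly $\operatorname{Var}_\gamma(gh^{\pm1})\le\operatorname{Var}_\gamma g+\operatorname{Var}_\gamma h$.

An open disc is *small* if the concentric open disc of eight times the radius lies in $X$. On any disc in $X$, the *branches* of $F$ are the functions $F\circ z$, where $z$ runs over the holomorphic local inverses of $\phi$.

**Proposition 4.** *Let $F$ be holomorphic on $\mathbb D$ and satisfy (2). Suppose that its branches span a space of finite dimension $r\ge1$. Let $f$ be a linear combination of branches on a small disc. If $\gamma$ is an arc in that disc on which $f$ has no zeros, then*
$$\operatorname{Var}_\gamma f=O\big(r^2(B+rs)\big).$$

We first prove three known elementary lemmas. The first is Voorhoeve's complex Rolle theorem [Vo], [KY].

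**Lemma 5.** *If $g$ and $g'$ have no zeros or poles on an arc $\gamma$, then $\operatorname{Var}_\gamma g\le\operatorname{Var}_\gamma g'+3\pi$.*

*Proof.* Parametrize $\gamma$ by arc length. Put $\psi=g\circ\gamma$, and let $\theta$ be a continuous argument of $\psi'/\psi$. Then $(\arg\psi)'=\operatorname{Im}(\psi'/\psi)$ has the sign of $\sin\theta$, so
$$|(\arg\psi)'|=\operatorname{sgn}(\sin\theta)\,\big((\arg\psi')'-\theta'\big).$$
The first term integrates to at most $\operatorname{Var}_\gamma g'+2\pi$, since the tangent of $\gamma$ turns by at most $2\pi$. The second contributes at most $\pi$, since the integral of $\operatorname{sgn}\sin\theta$ over any interval has modulus at most $\pi$. ∎

**Lemma 6.** *Let $g\not\equiv0$ be holomorphic near $\{|t|\le4\}$, and suppose $|g|\le e^b|g(t_1)|$ there for some $|t_1|\le1$. Then $\operatorname{Var}_\gamma g=O(b)$ for every arc $\gamma\subset\mathbb D$ free of zeros of $g$.*

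*Proof.* Normalize $g(t_1)=1$. Let $\nu$ be the number of zeros $\tau$ of $g$ with $|\tau|\le2$. Divide $g$ by the corresponding Blaschke factors $4(t-\tau)/(16-\bar\tau t)$, and call the quotient $\tilde g$.

Each factor has modulus $1$ on $|t|=4$ and modulus at most $6/7$ at $t_1$. Thus $|\tilde g|\le e^b$ and $|\tilde g(t_1)|\ge(7/6)^\nu$, so $\nu=O(b)$. Each factor is a Möbius map, so its variation of argument on $\gamma$ is at most $2\pi$.

The function $b-\log|\tilde g|$ is nonnegative and harmonic on $|t|<2$, and is at most $b$ at $t_1$. By Harnack's inequality, the norm $|\tilde g'/\tilde g|$ of its gradient is $O(b)$ on $\mathbb D$. Finally, $\gamma$ has length at most $2\pi$. ∎

The third lemma is Gaussian elimination with pivoting. For $k$ vectors in $\mathbb C^r$, let $\det_k$ be the determinant of their first $k$ coordinates. Put $\det_0=1$.

**Lemma 7.** *Every bounded spanning set $\Xi\subset\mathbb C^r$ contains vectors $\xi_1,\dots,\xi_r$ such that*
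$$|\det\nolimits_k(\eta_1,\dots,\eta_k)|\le2^kk!\,|\det\nolimits_k(\xi_1,\dots,\xi_k)|$$
*for all $k\le r$ and all $\eta_1,\dots,\eta_k\in\Xi$.*

*Proof.* Define inductively
$$\ell_k(\xi)=\frac{\det_k(\xi_1,\dots,\xi_{k-1},\xi)}{\det_{k-1}(\xi_1,\dots,\xi_{k-1})}.$$
This linear form is the $k$-th coordinate plus a combination of earlier coordinates. Choose $\xi_k\in\Xi$ with $|\ell_k(\xi_k)|\ge\frac12\sup_\Xi|\ell_k|>0$. Then
$$|\det\nolimits_k(\eta_1,\dots,\eta_k)|=|\det(\ell_i(\eta_j))_{i,j\le k}|\le k!\prod_{i\le k}2|\ell_i(\xi_i)|,$$
and the product telescopes. ∎

**Proof of Proposition 4.** An affine change of $t$ only changes $C$ in (2). So assume that the small disc is $\{|t|<1\}$ and that $\{|t|<8\}\subset X$.

*Step 1: a bound common to all branches.* Let $t\in X$ and $\rho=\operatorname{dist}(t,\Sigma)$. Note that $\rho\le C(1+|t|)$. Every local inverse $z$ of $\phi$ at $t$ extends injectively to the disc of radius $\rho$ about $t$. For $|\tau-t|\le\rho/2$, Koebe and Schwarz–Pick give
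$$|z'(t)|\le81|z'(\tau)|\le324\,(1-|z(\tau)|)/\rho .$$
By (2), $|z'(t)F(z(\tau))|\le C(1+|t|)^B/\rho$. Cauchy's estimates now give
$$|z'(t)\,(F\circ z)^{(j)}(t)|\le C(1+|t|)^B\rho^{-j-1}\qquad(0\le j<r), \tag{3}$$
with $C$ independent of $t$ and of the inverse $z$.

*Step 2: subharmonic functions.* Let $W$ denote the Wronskian. For $1\le k\le r$, put
$$P(t)=\prod_{\sigma\in\Sigma}(t-\sigma),\qquad n_k=\frac{k(k+1)}2,\qquad N_k=kB+sn_k .$$
Define
$$u_k(t)=\log\sup_{z_1,\dots,z_k}\big|P^{n_k}\,z_1'\cdots z_k'\;W(F\circ z_1,\dots,F\circ z_k)\big|(t),$$
where the supremum is over all $k$-tuples of local inverses of $\phi$ at $t$. This is a single-valued function on $X$. It is not identically $-\infty$, because there are $k$ linearly independent branches. Since $|P(t)|/\rho\le C(1+|t|)^s$, estimate (3) gives
$$u_k(t)\le N_k\log(1+|t|)+C. \tag{4}$$

Locally, $e^{u_k}$ is the supremum of the moduli of a uniformly bounded, hence equicontinuous, family of holomorphic functions. So $e^{u_k}$ is continuous and $u_k$ is subharmonic. By (4), $u_k$ is bounded above near $\Sigma$, and therefore extends subharmonically to $\mathbb C$.

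The maximum $A_k(\varrho)=\max_{|t|\le\varrho}u_k$ is then a convex function of $\log\varrho$ on the whole real line. By (4), its slope never exceeds $N_k$. Consequently
$$A_k(4)-A_k(1/2)\le N_k\log8 . \tag{5}$$
The constant $C$ has disappeared.

*Step 3: one good point.* The function $v_k=A_k(4)-u_k$ is nonnegative and superharmonic on $|t|<4$. By (5), it is at most $N_k\log8$ at some point with $|t|\le1/2$. The Poisson kernel of the unit disc at that point is at least $1/3$. So the mean of $v_k$ over the unit circle is at most $3N_k\log8\le7N_k$. Hence some $t_1$ with $|t_1|=1$ satisfies
$$\sum_kv_k(t_1)\le7\sum_kN_k . \tag{6}$$

*Step 4: one good basis.* Consider the vectors
$$z'(t_1)\,\big((F\circ z)^{(j)}(t_1)\big)_{0\le j<r}\in\mathbb C^r,$$
where $z$ runs over all local inverses. They are bounded by (3). They span $\mathbb C^r$, because $u_r(t_1)>-\infty$ by (6). Lemma 7 selects inverses $z_1,\dots,z_r$, which extend to $|t|<8$. Put
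$$f_k=F\circ z_k,\qquad W_k=W(f_1,\dots,f_k),\qquad\Phi_k=P^{n_k}z_1'\cdots z_k'.$$
Then
$$|\Phi_kW_k|(t_1)\ge\frac{e^{u_k(t_1)}}{2^kk!},\qquad|\Phi_kW_k|\le e^{A_k(4)}\ \text{ on }|t|\le4 .$$
In particular, $f_1,\dots,f_r$ is a basis of the span of the branches.

On $|t|\le4$, each $|t-\sigma|$ varies by a factor of at most $3$, and each $|z_j'|$ by a factor of at most $81$. Therefore
$$\log\frac{\max_{|t|\le4}|W_k|}{|W_k(t_1)|}\le v_k(t_1)+\log\big(2^kk!\,3^{sn_k}81^k\big)=v_k(t_1)+O(N_k).$$
By Lemma 6 and (6), every arc $\gamma\subset\mathbb D$ avoiding the zeros of the $W_k$ satisfies
$$\sum_k\operatorname{Var}_\gamma W_k=O\Big(\sum_kN_k\Big)=O\big(r^2(B+rs)\big). \tag{7}$$

*Step 5: division and differentiation.* This is the classical Frobenius–Pólya procedure, applied to Abelian integrals in [NY]. Put $W_0=1$, $g_0=f$ and $g_k=W(f_1,\dots,f_k,f)$. Then $g_r\equiv0$, and Jacobi's Wronskian identity reads
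$$(g_{k-1}/W_k)'=W_{k-1}\,g_k/W_k^2 .$$
Let $j$ be the first index with $g_j\equiv0$. Then $g_{j-1}$ is a nonzero constant multiple of $W_j$.

Since $\operatorname{Var}_\gamma f$ is continuous under small translations of $\gamma$, we may assume that $\gamma$ avoids the zeros of $g_0,\dots,g_{j-1}$ and of all the $W_k$. For $1\le k<j$, Lemma 5 applied to $g_{k-1}/W_k$ gives
$$\operatorname{Var}_\gamma g_{k-1}\le\operatorname{Var}_\gamma g_k+\operatorname{Var}_\gamma W_{k-1}+3\operatorname{Var}_\gamma W_k+3\pi .$$
Summing, $\operatorname{Var}_\gamma f\le4\sum_k\operatorname{Var}_\gamma W_k+3\pi r$. Now apply (7). ∎

## 5. Long annuli

Fix a component $J$ of $\mathbb R\setminus\Sigma$ and a family of ovals over $J$ with $I\not\equiv0$. The function $f=a^{m+1}I$ is real on $J$ and has the same zeros there as $I$. It is a branch of a function $F$ as in Lemma 3, whose branches span a space of dimension $r\le q\le d^2$. So the bound in Proposition 4 is at most a number $K\ge1$ with
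$$K=O\big(d^5(m+d^4)\big).$$

Two consequences hold for every nonzero linear combination of branches.

- **(a)** It has at most $K$ zeros in any small disc, by the argument principle.
- **(b)** Suppose it is continued, without meeting a zero, along a circle $|t-c|=\rho$ whose distance from $\Sigma$ is at least $\rho/2$. Then its argument varies by $O(K)$ per turn, since the circle splits into $O(1)$ arcs lying in small discs.

Put $L=150d^4$.

**Lemma 8.** *Let $c\in\mathbb R$ and $\alpha\le\beta$, and suppose that the annulus $e^{\alpha-L}\le|t-c|\le e^{\beta+L}$ misses $\Sigma$. Fix a sign, and suppose that the segment $\{c\pm e^u:\alpha\le u\le\beta\}$ lies in $J$. Then $f$ has $O(d^2K)$ zeros on this segment.*

*Proof.* Let $M\in GL_q(\mathbb Z)$ be the monodromy of $H_1(Y_t,\mathbb Z)$ around the annulus.

*The eigenvalues of $M$ are roots of unity.* We combine Borel's proof of the monodromy theorem [Sc, Lemma 4.5] with a trace argument of Dobrowolski [D].

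The map $w\mapsto c\pm e^w$ sends the strip $\alpha-L<\operatorname{Re}w<\beta+L$ into $X$. Lift it to a map $\zeta$ into $\mathbb D$. On the line $\operatorname{Re}w=\alpha$, Schwarz–Pick gives $|\zeta'|\le2(1-|\zeta|)/L$. Integrating,
$$\big(1-|\zeta(\alpha+2\pi ik)|\big)^{-1}\le Ce^{4\pi k/L}\qquad(k\ge0).$$
By Lemma 3, for every cycle $\delta$ on $Y_{c\pm e^\alpha}$ and every polynomial form $\eta$,
$$\Big|\int_{M^k\delta}\eta\Big|\le C_{\delta,\eta}\,e^{4\pi k/L}.$$
These forms span the cohomology. So all eigenvalues of $M$ have modulus at most $e^{4\pi/L}$.

Choose a prime $p$ with $4q<p<8q$, and let $1\le k\le q$. Since $e^{32\pi q^2/L}<2$, the integers $\operatorname{tr}M^k$ and $\operatorname{tr}M^{kp}$ have modulus at most $2q$. They are congruent modulo $p$, so they are equal. By Newton's identities, $M$ and $M^p$ have the same spectrum. Thus $\lambda\mapsto\lambda^p$ permutes the eigenvalues $\lambda_1,\dots,\lambda_q$ of $M$. These are nonzero, so they are roots of unity.

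*Counting zeros.* We use Petrov's trick in the manner of Roitman and Yakovenko [RY], as does [BNY].

Continue $g_0(w)=f(c\pm e^w)$ to the strip, and put $Tg(w)=g(w+2\pi i)$. By Cayley–Hamilton, $\prod_j(T-\lambda_j)g_0=0$. Define
$$g_j=\frac1{2i}\big(\bar\lambda_jT-\lambda_jT^{-1}\big)g_{j-1}=\frac{\bar\lambda_j}{2i}\,T^{-1}(T+\lambda_j)(T-\lambda_j)g_{j-1}.$$
Then $g_q\equiv0$, and each $g_j$ is locally a combination of branches of $F$. By induction and Schwarz reflection, each $g_j$ is real for real $u$, and
$$g_j(u)=\operatorname{Im}\big(\bar\lambda_j\,g_{j-1}(u+2\pi i)\big). \tag{8}$$

Consider the rectangle $\alpha\le\operatorname{Re}w\le\beta$, $|\operatorname{Im}w|\le2\pi$. Enlarge $[\alpha,\beta]$ slightly, so that no $g_j\not\equiv0$ vanishes on its vertical sides. Let $Z_j$ be the number of zeros of $g_j$ on $[\alpha,\beta]$ with multiplicity, and put $Z_j=0$ if $g_j\equiv0$. We claim that
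$$Z_{j-1}\le Z_j+O(K). \tag{9}$$

Assume $g=g_{j-1}\not\equiv0$, and integrate $\operatorname{Im}(dg/g)$ around the rectangle. Each interior zero contributes $2\pi$, and each zero on a horizontal side contributes $\pi$. So the integral is at least $2\pi Z_{j-1}$.

By (b), the vertical sides contribute $O(K)$. On the top side, write
$$\bar\lambda_j\,g(u+2\pi i)=\chi(u)\psi(u),$$
where $\chi$ is a real polynomial and $\psi$ has no zeros on $[\alpha,\beta]$. Up to sign, this side contributes the increment of $\arg\psi$. By (8), $\operatorname{Im}\psi=g_j/\chi$ either vanishes identically or has at most $Z_j$ zeros. So the increment has modulus at most $\pi(Z_j+1)$. By reflection, the same holds for the bottom side.

This proves (9). Hence $Z_0=O(qK)=O(d^2K)$. ∎

## 6. Proof of Theorem 1

**Zeros outside $\Sigma$.** Keep $J$ and $f$ as in §5. The set $\Sigma$ contains the real parts of its points, so for $t\in J$ the distance to $\Sigma$ is attained at an endpoint of $J$. Thus $J$ is the union of at most two pieces of the form
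$$\{c\pm e^u:u\in\mathcal U\},\qquad\text{on which }\operatorname{dist}(c\pm e^u,\Sigma)=e^u .$$
Here $c$ is an endpoint of $J$, and $\mathcal U$ is a half-line or the whole line.

Call $u\in\mathcal U$ *near* if $\big|u-\log|\sigma-c|\big|\le L$ for some $\sigma\in\Sigma\setminus\{c\}$.

The near values are covered by $O(sL)$ subintervals of $\mathcal U$ of length at most $1/10$. The image of each lies in a small disc, since $e^{1/10}-1<1/8$. By (a), they account for $O(sLK)$ zeros.

The remaining values form at most $s$ intervals. Lemma 8 applies to every compact subinterval of each, with a bound independent of its length. So they account for $O(sd^2K)$ zeros.

Thus $f$ has $O(d^7K)$ zeros on $J$. By §2, there are at most $(s+1)d^2=O(d^5)$ choices of $J$ and of a family over it. Families with $I\equiv0$ have no isolated zeros. The total is $O(d^{12}K)$.

**Zeros in $\Sigma$.** An oval on a real level $c\in\Sigma$ extends to a family whose integral $I$ is holomorphic near $c$. For $t>c$ this is one of the $O(d^5)$ families above, and distinct ovals give distinct families. If $I\not\equiv0$, apply (b) to $f=a^{m+1}I$ on a sufficiently small circle about $c$. This gives
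$$\operatorname{ord}_cI\le\operatorname{ord}_cf=O(K).$$
So these ovals contribute $O(d^5K)$.

Altogether,
$$\mathcal N(H,\omega)=O(d^{12}K)=O\big(d^{17}(m+d^4)\big).$$
Since $d\le n+1$, Theorem 1 follows. ∎
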